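# Invariably generated linear groups need not be virtually solvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group is *invariably generated* (IG) if no proper subgroup meets every conjugacy class. Kantor, Lubotzky and Shalev asked whether every IG linear group is virtually solvable. We show that the answer is no: $\mathrm{Sp}_{2n}(\mathbb Z)$ and $\mathrm{Sp}_{2n}(\mathbb Q)$ are IG for $n\ge2$, as are their analogues in all root systems with two root lengths. The proof goes through a local-to-global conjugacy theorem that needs no quasiconvexity hypothesis. We also show that $\mathrm{SL}_n(\mathbb Z[i])$ is not IG for $n\ge 3$, so the congruence subgroup property does not imply IG. Finally, $\mathrm O(4,2;\mathbb Z)$ is IG while its index two subgroup $\mathrm{SO}(4,2;\mathbb Z)$ is not.

## 1. Introduction

Call a subgroup $H\le\Gamma$ *conjugacy complete* if every element of $\Gamma$ is conjugate into $H$. Thus $\Gamma$ is IG if its only conjugacy complete subgroup is $\Gamma$. It is *finitely invariably generated* (FIG) if there are finitely many conjugacy classes such that no proper subgroup meets all of them.

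### Previous results

Finite groups are IG, by Jordan. Wiegold [W] showed that the class of IG groups is closed under extensions, contains all virtually solvable groups, and contains no nonabelian free group.

Kantor, Lubotzky and Shalev [KLS] proved that a linear group is FIG if and only if it is finitely generated and virtually solvable. They asked the following questions.

1. **Is every IG linear group virtually solvable?** (Problem 8, repeated in [GN, §9].)
2. For arithmetic groups, is IG correlated with the congruence subgroup property (CSP), that is, with finiteness of the congruence kernel?
3. Does IG pass to subgroups of finite index? (Problem 1, also asked by Wiegold.)

To our knowledge, all previous results on lattices in noncompact semisimple groups were negative. Gelander [Ge] proved that nonelementary convergence groups, in particular rank one lattices, are not IG.

Gelander and Meiri [GM1] published an example intended to show that CSP does not imply IG. Their revised version [GM2] reports a gap in that proof and treats "regular" lattices instead. The examples offered there are cocompact lattices in $\mathrm{SL}_3(\mathbb R)$ for which CSP is not known.

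Minasyan [Mi] and Goffer–Lazarovich [GL] answered question 3 negatively. They also constructed finitely generated IG groups that are not FIG. Their groups are direct limits of small cancellation quotients, and Cox and Thillaisundaram [CT] ask for more natural examples of the latter kind.

### New results

**Theorem A.** *The following groups are IG.*

*(a) $\mathbf G(R)$, where $\mathbf G$ is a simply connected Chevalley group of type $B_n$ or $C_n$ ($n\ge2$), $F_4$ or $G_2$, and $R$ is any ring with $\mathbb Z\subseteq R\subseteq\mathbb Q$.*

*(b) Every arithmetic subgroup of $\mathrm{Sp}_{2n}(\mathbb Q)$, $n\ge2$, that contains a noncentral involution.*

*(c) Every arithmetic subgroup of $\mathrm O(f,\mathbb Q)$ that contains a reflection, where $f$ is a nondegenerate rational quadratic form of dimension at least 5 and Witt index at least 2.*

*(d) $\mathbf G(\mathbb Z)\rtimes\langle\sigma\rangle$, where $\mathbf G$ is a simply connected Chevalley group of type $A_{2m-1}$ ($m\ge2$), $D_n$ ($n\ge4$) or $E_6$, and $\sigma$ is a pinned graph automorphism of order two.*

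Write $\mathrm O(n,2;\mathbb Z)$ for the integral orthogonal group of $x_1^2+\dots+x_n^2-x_{n+1}^2-x_{n+2}^2$.

**Theorem B.** *No finite index subgroup of the following groups is IG.*

*(a) $\mathrm{SL}_n(\mathfrak o)$, where $n\ge3$ and $\mathfrak o$ is the ring of integers of an imaginary quadratic field.*

*(b) $\mathrm{SO}(n,2;\mathbb Z)$, where $n\ge4$ is even.*

**Corollary C.**

1. *There are IG linear groups that are not virtually solvable. They can be chosen finitely presented and torsion-free, or infinite and simple.*
2. *Among arithmetic groups with CSP, some are IG and some are not.*
3. *For $n\ge3$, the group $\mathrm O(n,2;\mathbb Z)$ is IG, while $\mathrm{SO}(n,2;\mathbb Z)$ is IG if and only if $n$ is odd. So IG does not pass to index two subgroups even for finitely presented linear groups.*
4. *The finitely presented group $\mathrm{Sp}_4(\mathbb Z)$ is IG but not FIG.*

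We do not decide whether $\mathrm{SL}_n(\mathbb Z)$, $n\ge 3$, or $\mathrm{SL}_n(\mathbb Q)$ is IG (Problems 6 and 7 of [KLS]). For even $n\ge4$, Theorem A(d) gives an IG group containing $\mathrm{SL}_n(\mathbb Z)$ with index two.

### Method

Our framing of the problem is suggested by the local-to-global theorem of Bogopolski and Bux [BB]. It says that in a relatively hyperbolic group, if a nonparabolic subgroup $H_2$ is elementwise conjugate into a relatively quasiconvex subgroup $H_1$, then a finite index subgroup of $H_2$ is conjugate into $H_1$. By Jordan's theorem, IG is exactly this conclusion when $H_2$ is the whole group and $H_1$ is arbitrary.

Their proof applies the hypothesis to well-chosen test elements. It shows that a coincidence is forced whatever the unknown conjugators are, and it ends with a finite covering lemma. Our proof in higher rank has a similar outline, with a different source of coincidences. In [BB] they come from thin polygons and quasiconvexity. Here they come from an identity that holds between *any* conjugate of a long root element and *any* conjugate of a certain torsion element. No hypothesis on $H_1$ is then needed (Theorem 5.2).

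Such identities are known from work of Tomanov [T] and Gordeev [Go], and Stepanov [St] used them to describe overgroups of elementary groups. We prove the ones we need. The proof of Theorem B follows the ping-pong scheme of [Ge, GM2], but it does not require elements to have attracting points.

## 2. A short proof for $\mathrm{Sp}_{2n}(\mathbb Z)$

**Lemma 2.1.** *Let $H$ be conjugacy complete in $\Gamma$.*

*(a) If $H$ has finite index, then $H=\Gamma$.*

*(b) If $\Gamma\le\mathrm{GL}_N(\mathbb Z)$, then $H$ and $\Gamma$ have the same Zariski closure.*

*Proof.* A finite group is not the union of the conjugates of a proper subgroup. So $H$ maps onto every finite quotient of $\Gamma$. Applying this to the quotient by the normal core of $H$ gives (a).

For (b), let $F$ be an integer polynomial vanishing on $H$, and let $\gamma\in\Gamma$. For every $m$ there is $h\in H$ with $h\equiv\gamma \pmod m$. So every $m$ divides $F(\gamma)$, and $F(\gamma)=0$. ∎

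Bajpai, Dona and Nitsche [BDN, Lemma 1] deduced the following from a theorem of Singh and Venkataramana. *For $n\geq 2$, a Zariski dense subgroup of $\mathrm{Sp}_{2n}(\mathbb Z)$ has finite index if it contains two transvections whose directions are linearly independent and orthogonal.*

Let $H$ be conjugacy complete in $\mathrm{Sp}_{2n}(\mathbb Z)$, $n\ge2$, and let $\omega$ be the symplectic form. Then $H$ is Zariski dense. It contains a transvection $t$ and a conjugate $s$ of the involution $(-I_2)\oplus I_{2n-2}$. For every vector $v$,

$$\omega(v,sv)=\omega(sv,s^2v)=-\omega(v,sv),\qquad\text{so}\qquad \omega(v,sv)=0. \tag{2.1}$$

By density, after conjugating $t$ within $H$ we may assume that its direction $v$ lies in neither eigenspace of $s$. Then $t$ and $sts^{-1}$ have independent orthogonal directions $v$ and $sv$. So $H$ has finite index, and $H=\mathrm{Sp}_{2n}(\mathbb Z)$ by Lemma 2.1(a).

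This already answers question 1. The general proof below does not use [BDN].

## 3. Extremal elements and small automorphisms

In Sections 3–5, $\mathfrak g$ is an absolutely simple Lie algebra over $\mathbb Q$. We write $\mathrm{Aut}(\mathfrak g)$ for its group of rational automorphisms and $G$ for the connected adjoint algebraic group. Let $\kappa$ be the invariant form for which long roots have squared length 2.

An element of $\mathfrak g_{\mathbb C}$ is *extremal* if it is $G(\mathbb C)$-conjugate to a nonzero long root vector. In simply laced types all roots count as long. Let $\mathcal E$ be the set of extremal elements. We use the following standard facts about this minimal nilpotent orbit.

**(E1)** $\mathcal E$ is a single $G(\mathbb C)$-orbit, hence irreducible. It spans $\mathfrak g_{\mathbb C}$ and is stable under automorphisms and nonzero scalars. The set $\mathcal E\cup\{0\}$ is closed.

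**(E2)** For $x\in\mathcal E$ and $w\in\mathfrak g_{\mathbb C}$, we have $\kappa(x,x)=0$ and $[x,[x,w]]=-2\kappa(x,w)x$.

**(E3)** The stabilizer $P_x$ of $\mathbb Cx$ is a parabolic subgroup. The nilradical $\mathfrak u_x$ of its Lie algebra has centre $\mathbb Cx$, and it contains $[x,w]$ whenever $\kappa(x,w)=0$. Every $P_x$-invariant subspace $\mathfrak s$ with $\mathbb Cx\subsetneq\mathfrak s\subseteq\mathfrak u_x$ is the nilradical of a proper parabolic subalgebra.

To see (E3), take $x$ to be a highest root vector and grade $\mathfrak g_{\mathbb C}=\bigoplus_{i=-2}^2\mathfrak g_i$ by its coroot. Then $\mathfrak g_2=\mathbb Cx$, $\mathfrak u_x=\mathfrak g_1\oplus\mathfrak g_2$ and $x^\perp=\mathfrak g_{\ge-1}$. Outside type $A$, the $\mathfrak g_0$-module $\mathfrak g_1$ is irreducible, so $\mathfrak s=\mathfrak u_x$. In type $A$, the only other possibilities are the off-diagonal parts of the first row and of the last column. Both are nilradicals of maximal parabolic subalgebras.

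**Definition.** An automorphism $s\ne1$ of $\mathfrak g_{\mathbb C}$ is *small* if $\kappa(y,sy)=0$ for every $y\in\mathcal E$.

Conjugates of a small automorphism are small. We call a group element small if its adjoint action is small.

**Lemma 3.1.** *Noncentral involutions in $\mathrm{Sp}_{2n}$ are small. Reflections in $\mathrm O_N$, $N\ge5$, are small, and so are their negatives.*

*Proof.* In $\mathfrak{sp}_{2n}$ the extremal elements are the maps $y_v=\omega(v,\cdot)v$ with $v\ne0$. Since $\mathrm{tr}(y_vy_w)=-\omega(v,w)^2$, the first claim follows from (2.1).

Let $b$ be the symmetric form, and identify $\mathfrak{so}(V)$ with $\Lambda^2V$. The extremal elements are the bivectors $u\wedge w$ where $u,w$ span a totally isotropic plane. The form $\kappa$ is proportional to

$$B(u\wedge w,u'\wedge w')=b(u,u')b(w,w')-b(u,w')b(w,u'). \tag{3.1}$$

A reflection $r$ fixes a nonzero vector of every plane, so we may assume $ru=u$. Then $B(u\wedge w,u\wedge rw)=0$. ∎

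**Lemma 3.2.** *Let $s$ be an automorphism of order 2 or 3 with fixed subalgebra $\mathfrak l$, and put $\mathfrak m=\mathfrak l^\perp$. Suppose that the Casimir operator of $(\mathfrak l,\kappa)$ acts on $\mathfrak l$ and $\mathfrak m$ by real scalars $c_{\mathfrak l}>c_{\mathfrak m}$. Then $s$ is small.*

*Proof.* Write $y\in\mathcal E$ as $y_{\mathfrak l}+y_{\mathfrak m}$ and put $A=\kappa(y_{\mathfrak l},y_{\mathfrak l})$. Then $\kappa(y_{\mathfrak m},y_{\mathfrak m})=-A$. Let $(X_i)$ and $(X^i)$ be dual bases of $\mathfrak l$. By (E2) and invariance of $\kappa$,

$$-2A=\sum_i\kappa([y,[y,X_i]],X^i)=\sum_i\kappa(y,[X_i,[X^i,y]])=(c_{\mathfrak l}-c_{\mathfrak m})A .$$

Hence $A=0$. The operator $s+s^{-1}$ is scalar on each of $\mathfrak l$ and $\mathfrak m$. So $2\kappa(y,sy)=\kappa(y,(s+s^{-1})y)=0$. ∎

The lemma applies in the following cases. The table lists the eigenvalues $(\lambda,\lambda+2\rho)$, with long roots of $\mathfrak l$ of squared length 2. The form $\kappa|_{\mathfrak l}$ is a positive multiple of this normalization, so the inequality is unaffected.

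| $\mathfrak g$ | $\mathfrak l$ | $\mathfrak m$ | $c_{\mathfrak l}$ | $c_{\mathfrak m}$ |
|---|---|---|---|---|
| $A_{2m-1}$, $m\ge2$ | $C_m$ | $\Lambda^2_0$ | $2m+2$ | $2m$ |
| $D_n$, $n\ge4$ | $B_{n-1}$ | vector | $4n-6$ | $2n-2$ |
| $E_6$ | $F_4$ | $26$ | $18$ | $12$ |
| $F_4$ | $B_4$ | $16$ | $14$ | $9$ |
| $G_2$ | $A_2$ | $3\oplus3^*$ | $6$ | $8/3$ |

The first three rows show that the graph automorphisms in Theorem A(d) are small.

**Lemma 3.3.** *For $\mathbf G$ as in Theorem A(a), the group $\mathbf G(\mathbb Z)$ contains a small element.*

*Proof.* In type $C_n$, take $(-I_2)\oplus I_{2n-2}$.

In type $B_n$ we have $\mathbf G=\mathrm{Spin}(q)$ with $q=x_0^2+\sum_{i=1}^n x_iy_i$. There are pairwise orthogonal integral vectors $e_0,e_1^\pm,\dots,e_n^\pm$ with $q(e_0)=1$ and $q(e_i^\pm)=\pm1$. Omit $e_0$ if $n$ is even, and omit $e_1^-$ if $n$ is odd. The Clifford product of the remaining $2n$ vectors has norm 1, so it lies in $\mathbf G(\mathbb Z)$. It acts as minus the reflection in the omitted vector.

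In types $F_4$ and $G_2$, let $\beta$ be a short root and let $\varphi_\beta:\mathrm{SL}_2\to\mathbf G$ be the associated homomorphism over $\mathbb Z$.

For $F_4$, use the usual coordinates, take $\beta=e_1$, and put $s=\varphi_\beta(-I)$. It acts by $-1$ on the root spaces of the sixteen roots $\frac12(\pm1,\pm1,\pm1,\pm1)$ and trivially on the others. This is the fourth row of the table.

For $G_2$, put $s=\varphi_\beta(g)$ with $g\in\mathrm{SL}_2(\mathbb Z)$ of order 3. Over $\mathbb C$ it is conjugate to $\beta^\vee(e^{2\pi i/3})$. The integer $\langle\alpha,\beta^\vee\rangle$ is divisible by 3 exactly when $\alpha$ is long. This is the fifth row. ∎

## 4. Two test elements force arithmeticity

A *root element* is an automorphism $\exp(\mathrm{ad}\,y)$ with $y\in\mathcal E\cap\mathfrak g$. A subgroup of $\mathrm{Aut}(\mathfrak g)$ is *arithmetic* if it is commensurable with the stabilizer of a $\mathbb Z$-lattice in $\mathfrak g$.

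**Theorem 4.1.** *Let $H\le\mathrm{Aut}(\mathfrak g)$ have Zariski closure containing $G$. If $H$ contains a root element and a small automorphism, then $H$ contains an arithmetic subgroup.*

We use the following theorem of Benoist and Miquel [BM], which extends work of Raghunathan, Venkataramana and Oh.

> *Let $G$ be a simple real algebraic group of real rank at least 2, and let $U$ be the unipotent radical of a proper real parabolic subgroup. A discrete Zariski dense subgroup of $G(\mathbb R)$ that contains a lattice of $U(\mathbb R)$ is a lattice in $G(\mathbb R)$.*

For $H\le\mathrm{Aut}(\mathfrak g)$, put

$$N(H)=\{x\in\mathfrak g\text{ nilpotent}:\ \exp(m\,\mathrm{ad}\,x)\in H\text{ for some integer }m\ge1\}.$$

This set is stable under $H$ and under multiplication by rational numbers.

**Lemma 4.2.** *If $\mathfrak n\subseteq\mathfrak g$ is a subalgebra consisting of nilpotent elements, then $N(H)\cap\mathfrak n$ is a $\mathbb Q$-subalgebra.*

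*Proof.* The group $U=\exp(\mathrm{ad}\,\mathfrak n)$ is nilpotent and uniquely divisible. In a nilpotent group, the elements having a positive power in a given subgroup form a subgroup, and it is closed under taking roots. Apply this to $H\cap U$. Under the Malcev correspondence, the root-closed subgroups of $U$ correspond to the $\mathbb Q$-subalgebras of $\mathfrak n$. ∎

**Lemma 4.3.** *Let $x,y_1,y_2\in\mathcal E$ with $[y_1,y_2]=0$. Put $a_i=\kappa(x,y_i)$ and $z=a_1y_2-a_2y_1$.*

*(a) The subalgebra generated by $x$ and $z$ consists of nilpotent elements, and $[x,z]\in\mathfrak u_x$.*

*(b) If $y_1,y_2$ are linearly independent and $a_1a_2\ne0$, then $[x,z]\notin\mathbb Cx$.*

*Proof.* (a) We have $\kappa(x,z)=0$, so $[x,z]\in\mathfrak u_x$ by (E3). Put $c=[z,x]$ and $d=[z,c]$. By (E2), $[x,c]=0$. Therefore

$$[x,d]=[[x,z],c]+[z,[x,c]]=0.$$

Each cubic monomial in the commuting operators $\mathrm{ad}\,y_1,\mathrm{ad}\,y_2$ contains a factor $(\mathrm{ad}\,y_i)^2$. The image of this factor is $\mathbb Cy_i$, which both operators kill. Hence $(\mathrm{ad}\,z)^3=0$, and $[z,d]=0$.

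So $x,z,c,d$ span a nilpotent Lie algebra. By Lie's theorem, its adjoint action on $\mathfrak g_{\mathbb C}$ is triangular in some basis. The generators $x$ and $z$ act nilpotently, so the action is strictly triangular.

(b) Suppose $[x,z]\in\mathbb Cx$. Since $\mathrm{ad}\,z$ is nilpotent, $[x,z]=0$. That is, $a_1[y_2,x]=a_2[y_1,x]$. Put $w=[y_1,[y_2,x]]=[y_2,[y_1,x]]$. Applying $\mathrm{ad}\,y_1$ and $\mathrm{ad}\,y_2$ to the equation and using (E2) gives $w=-2a_2y_1$ and $w=-2a_1y_2$. This contradicts independence. ∎

*Proof of Theorem 4.1.* Let $s\in H$ be small. The finite index subgroup $H^\circ=H\cap G$ is Zariski dense in $G$.

**Step 1. $N(H)$ contains two independent commuting extremal elements.**

Not every element of $\mathcal E$ is an eigenvector of $s$. Otherwise the irreducible set $\mathcal E$ would lie in one eigenspace, so $s$ would be a scalar automorphism and hence trivial. The set $N(H)\cap\mathcal E$ is nonempty and $H^\circ$-invariant, so it is Zariski dense in $\mathcal E$. Choose $y$ in it such that $y'=sy$ is not proportional to $y$.

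Then $y'\in N(H)\cap\mathcal E$, and $\kappa(y,y')=0$ by smallness. If $[y,y']=0$, we are done.

Otherwise, by (E2), $[y,y']$ commutes with $y$ and $y'$. So $y,y'$ generate a Heisenberg algebra, which consists of nilpotent elements by Lie's theorem. Lemma 4.2 gives $[y,y']\in N(H)$. This element is extremal, because it is the nonzero limit as $t\to\infty$ of

$$t^{-1}\exp(t\,\mathrm{ad}\,y)y'=t^{-1}y'+[y,y'].$$

It is not proportional to $y$, because $\mathrm{ad}\,y'$ is nilpotent. So $y$ and $[y,y']$ form the required pair.

In either case, call the pair $y_1,y_2$.

**Step 2. $N(H)$ contains the nilradical of a proper rational parabolic subalgebra.**

Fix $x\in N(H)\cap\mathcal E$. For $g\in G(\mathbb C)$ define

$$z(g)=\kappa(x,gy_1)\,gy_2-\kappa(x,gy_2)\,gy_1,\qquad \phi(g)=[x,z(g)]\in\mathfrak u_x .$$

Let $h\in H^\circ$. Then $z(h)$ is a rational combination of two commuting elements of $N(H)$, so $z(h)\in N(H)$ by Lemma 4.2. Lemmas 4.3(a) and 4.2 now give $\phi(h)\in N(H)$.

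Let $\mathfrak s$ be the rational span of $x$ and $\phi(H^\circ)$. Lemma 4.2, applied to $\mathfrak u_x\cap\mathfrak g$, shows that $\mathfrak s\subseteq N(H)$.

The map $\phi$ is a morphism and $H^\circ$ is dense. So $\mathfrak s_{\mathbb C}$ is spanned by $x$ and all of $\phi(G(\mathbb C))$. If $p\in P_x$ and $px=\chi x$, then $\phi(pg)=\chi^{-2}p\,\phi(g)$. Hence $\mathfrak s_{\mathbb C}$ is $P_x$-invariant.

For generic $g$, both numbers $\kappa(x,gy_i)$ are nonzero, so $\mathfrak s_{\mathbb C}\ne\mathbb Cx$ by Lemma 4.3(b). By (E3), $\mathfrak s$ is the Lie algebra of the unipotent radical $U$ of a proper parabolic subgroup. That subgroup is the normalizer of $\mathfrak s$, so it is defined over $\mathbb Q$.

**Step 3. Conclusion.**

The real rank of $G$ is at least 2. Indeed, $P_{y_1}$ and $P_{y_2}$ are distinct proper real parabolic subgroups. In rank one they would be opposite minimal parabolics, and the Lie algebra of their intersection would contain no nonzero real nilpotent element. But it contains $y_1$.

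Let $\Lambda\le G(\mathbb Q)$ be arithmetic and put $H_0=H\cap\Lambda$. Every rational unipotent element has a positive power in $\Lambda$, so $N(H_0)=N(H)$. This set spans $\mathfrak g$, so $H_0$ is Zariski dense in $G$.

By Step 2, $H_0\cap U$ is a discrete Zariski dense subgroup of the unipotent group $U(\mathbb R)$. It is therefore a lattice in $U(\mathbb R)$ [R1, Chapter II]. By [BM], $H_0$ is a lattice in $G(\mathbb R)$, and so it has finite index in $\Lambda$. ∎

## 5. From local to global conjugacy: proof of Theorem A

**Theorem 5.1.** *Suppose $\mathfrak g$ contains a rational extremal element. Let $\rho:\Gamma\to\mathrm{Aut}(\mathfrak g)$ be a homomorphism with finite kernel and arithmetic image. If $\rho(\Gamma)$ contains a small automorphism, then $\Gamma$ is IG.*

*Proof.* Let $H$ be conjugacy complete in $\Gamma$. Then $\rho(H)$ is conjugacy complete in $\rho(\Gamma)$.

The arithmetic group $\rho(\Gamma)$ preserves a lattice and contains a root element. Its Zariski closure contains $G$, by Borel's density theorem. By Lemma 2.1(b), the closure of $\rho(H)$ also contains $G$. By conjugacy completeness, $\rho(H)$ contains a root element and a small automorphism.

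Theorem 4.1 shows that $\rho(H)$ has finite index in $\rho(\Gamma)$. So $H$ has finite index in $\Gamma$, and Lemma 2.1(a) gives $H=\Gamma$. ∎

Isogenies take arithmetic groups to arithmetic groups. So Theorem 5.1 and Section 3 prove Theorem A(b), (c), (d), and also (a) for $R=\mathbb Z$. In (c), a rational totally isotropic plane supplies the extremal element.

For other rings we allow rational conjugators. The result is a higher rank analogue of the theorem of [BB].

**Theorem 5.2.** *Let $\mathbf G$ be as in Theorem A(a). Let $H_2\le\mathbf G(\mathbb Q)$ be an arithmetic subgroup containing a small element, and let $H_1\le\mathbf G(\mathbb Q)$ be any subgroup. If $H_2$ is elementwise conjugate into $H_1$ in $\mathbf G(\mathbb Q)$, then $H_1$ contains a finite index subgroup of $H_2$.*

*Proof.* The group $\mathrm{Ad}(H_1)$ contains a root element and a small automorphism, and $\mathrm{Ad}$ has finite kernel. By Theorem 4.1 it suffices to show that the Zariski closure $M$ of $H_1$ is $\mathbf G$.

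Prasad and Rapinchuk [PR] proved the following. Every finitely generated Zariski dense subgroup of $\mathbf G(\mathbb Q)$ contains a regular semisimple element $\gamma$ of infinite order such that, for $T=Z_{\mathbf G}(\gamma)^\circ$, the image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ in $\mathrm{GL}(X^*(T))$ contains the Weyl group $W$.

Thus $H_2$ contains such an element, and by rational conjugacy so does $H_1$. Since $W$ acts irreducibly on $X^*(T)\otimes\mathbb Q$, the torus $T$ has no proper nontrivial rational subtorus. So $\langle\gamma\rangle$ is Zariski dense in $T$, and $T\subseteq M$.

It follows that
$$\mathfrak h:=\mathrm{Lie}(M)_{\mathbb C}=\mathfrak t\oplus\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha$$
for a Galois-stable set of roots $\Psi$. This set is $W$-stable, so $\Psi=-\Psi$. Hence $\mathfrak h$ is reductive of full rank $r$, and $\mathfrak g_{\mathbb C}=\mathfrak h\oplus\mathfrak h^\perp$.

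The group $H_2$ contains a regular unipotent element, so $\mathfrak h$ contains a regular nilpotent element $e$ of $\mathfrak g$. The centralizer of $e$ has dimension exactly $r$ in $\mathfrak g_{\mathbb C}$ and at least $r$ in $\mathfrak h$. So the nilpotent operator $\mathrm{ad}\,e$ is injective on the invariant subspace $\mathfrak h^\perp$. This forces $\mathfrak h^\perp=0$. ∎

*Proof of Theorem A(a).* Let $\Sigma$ be the set of primes invertible in $R$. Let $\mathcal G$ be the group of finite adelic points of $\mathbf G$ that are integral outside $\Sigma$, so that $\mathbf G(R)=\mathbf G(\mathbb Q)\cap\mathcal G$.

Let $H$ be conjugacy complete in $\mathbf G(R)$. By Lemma 3.3 and Theorem 5.2, $H$ contains a finite index subgroup of $\mathbf G(\mathbb Z)$. Every such subgroup contains a principal congruence subgroup [BMS, Ma]. So $H\supseteq\mathbf G(\mathbb Q)\cap K$ for some compact open subgroup $K\le\mathcal G$.

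By strong approximation, the closure $\overline H$ of $H$ in $\mathcal G$ contains $K$. Thus $\overline H=HK$ is open, and $\overline H\cap\mathbf G(\mathbb Q)=H$.

Let $p\in\Sigma$. Let $t\in\mathbf G(R)$ be the value at $p$ of the sum of the positive coroots. It scales each root group $U_\alpha$ by a nonzero integer power of $p$. Some conjugate $\gamma t\gamma^{-1}$ lies in $H$, and it normalizes the open subgroup $\overline H\cap\mathbf G(\mathbb Q_p)$ of $\mathbf G(\mathbb Q_p)$. That subgroup therefore contains all the groups $\gamma U_\alpha(\mathbb Q_p)\gamma^{-1}$, which generate $\mathbf G(\mathbb Q_p)$.

So $\overline H$ is open and contains $\mathbf G(\mathbb Q_p)$ for every $p\in\Sigma$. It therefore has finite index in $\mathcal G$. Hence $H$ has finite index in $\mathbf G(R)$, and Lemma 2.1(a) finishes the proof. ∎

## 6. Groups that are not IG: proof of Theorem B

### 6.1. A ping-pong criterion

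Now let $\mathfrak g$ be an absolutely simple Lie algebra over $\mathbb R$ or $\mathbb C$, equipped with a norm. Let $\mathcal F\subseteq\mathbb P(\mathfrak g)$ be the compact set of lines spanned by extremal elements of $\mathfrak g$. Assume that $\mathcal F$ is a nonempty connected real-analytic submanifold.

The span of $\mathcal F$ is a nonzero ideal, so it equals $\mathfrak g$. By analyticity, a homogeneous polynomial either vanishes on $\mathcal F$ or has nowhere dense zero set in $\mathcal F$.

Call $[x]$ and $[y]$ *transverse* if $\kappa(x,y)\ne0$. Two subsets are transverse if every point of one is transverse to every point of the other. By (E2), transverse subsets are disjoint.

**Proposition 6.1.** *Let $\Gamma\le\mathrm{Aut}(\mathfrak g)$ be countable. Suppose that:*

*(i) the points $[x]$ with $x$ extremal and $\exp(\mathrm{ad}\,x)\in\Gamma$ are dense in $\mathcal F$;*

*(ii) for each $\gamma\in\Gamma\setminus\{1\}$, some $[x]\in\mathcal F$ has $\kappa(x,\gamma x)\neq0$;*

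*(iii) for each $\gamma\in\Gamma$ of infinite order, some $[x]\in\mathcal F$ has*
$$\liminf_{|j|\to\infty}\frac{|\kappa(x,\gamma^jx)|}{\|\gamma^j\|}>0.$$

*Then $\Gamma$ is not IG.*

*Proof.* Call the points in (i) *rational*. For such a point, fix a representative $x$ with $u_x=\exp(\mathrm{ad}\,x)\in\Gamma$. By (E2),

$$u_x^mw=w+m[x,w]-m^2\kappa(x,w)x .$$

So as $m\to\pm\infty$, the maps $u_x^m$ converge to the constant $[x]$, uniformly on compact sets transverse to $[x]$.

**Claim.** *Let $\gamma\ne1$. Let $[z]$ be a rational point with open neighbourhood $D$, and let $K\subseteq\mathcal F$ be compact and transverse to $[z]$. Then some $\Gamma$-conjugate $\delta$ of $\gamma$ satisfies $\delta^jK\subseteq D$ whenever $\delta^j\ne1$.*

Put $J=\{j:\gamma^j\ne1\}$. On unit vectors, the functions $x\mapsto|\kappa(x,\gamma^jx)|/\|\gamma^j\|$ are uniformly Lipschitz. By (iii), all but finitely many of them have a common positive lower bound on some nonempty open subset of $\mathcal F$. If $\gamma$ has finite order, there are only finitely many such functions to begin with. By (ii), each of the remaining functions with $j\in J$ has nowhere dense zero set.

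So we can choose a rational point $[x]$, transverse to $[z]$, with

$$\inf_{j\in J}|\kappa(x,\gamma^jx)|/\|\gamma^j\|>0 .$$

There are then $\varepsilon>0$ and a neighbourhood $O$ of $[x]$ such that

$$|\kappa(x,\gamma^jy)|\ge\varepsilon\|\gamma^j\|\,\|y\|\ge\varepsilon\|\gamma^jy\|\qquad([y]\in O,\ j\in J).$$

Hence the closure $C$ of $\bigcup_{j\in J}\gamma^jO$ is transverse to $[x]$. For large $m$, the element $g=u_x^mu_z^m$ satisfies $gK\subseteq O$ and $g^{-1}C\subseteq D$. Then $\delta=g^{-1}\gamma g$ proves the claim.

Put $W_0=\mathcal F$. Given a nonempty open set $W_i$, choose a rational point $[z_i]\in W_i$ and a point of $W_i$ transverse to it. Choose open neighbourhoods $D_i$ and $W_{i+1}$ of these two points, inside $W_i$, whose closures are transverse. For $i\geq 1$, the compact set

$$K_i=\overline{D_0}\cup\dots\cup\overline{D_{i-1}}\cup\overline{W_{i+1}}$$

is transverse to $[z_i]$ and contains every $D_l$ with $l\ne i$. The sets $D_i$ are pairwise disjoint.

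Enumerate $\Gamma\setminus\{1\}$ as $\gamma_1,\gamma_2,\dots$. The claim gives conjugates $\delta_i$ of $\gamma_i$ whose nontrivial powers send $K_i$ into $D_i$. The subgroup $H=\langle\delta_i:i\ge1\rangle$ is conjugacy complete.

A nonempty reduced word in the groups $\langle\delta_i\rangle$ sends $D_0$ into some $D_i$ with $i\ge1$. So every nontrivial element of $H$ moves $[z_0]$. Since $u_{z_0}\ne1$ fixes $[z_0]$, we have $H\ne\Gamma$. ∎

Quotients of IG groups are IG. So it suffices to apply the proposition to the adjoint images of the groups in Theorem B and of their finite index subgroups.

### 6.2. Proof of Theorem B(a)

Take $\mathfrak g=\mathfrak{sl}_n(\mathbb C)$. The extremal elements are the operators $x=v\otimes f$, where $v\ne0$ is a vector, $f\ne0$ is a linear form and $f(v)=0$. So $\mathcal F$ is the connected manifold of incident point–hyperplane pairs. The pairs defined over the imaginary quadratic field are dense, which gives (i).

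We have
$$\kappa(x,\gamma x\gamma^{-1})=f(\gamma v)\,f(\gamma^{-1}v).$$
If this vanishes identically, then one factor does. Then every vector is an eigenvector of $\gamma$, so $\gamma$ is scalar. This gives (ii).

For (iii), let $\gamma$ have infinite order. Since $\|\mathrm{Ad}\,\gamma^j\|\le\|\gamma^j\|\|\gamma^{-j}\|$, it suffices to find $v$ and $f$ with $f(v)=0$ and $|f(\gamma^jv)|\asymp\|\gamma^j\|$ as $j\to\pm\infty$.

Suppose first that all eigenvalues have modulus 1. By discreteness the powers of $\gamma$ are unbounded, so a largest Jordan block has size $d+1\ge2$. Let $\lambda$ be its eigenvalue and $v$ a cyclic vector of the block. Choose $f$ with $f(v)=0$ and $f((\gamma-\lambda)^dv)\ne0$. Then $|f(\gamma^jv)|\asymp|j|^d\asymp\|\gamma^j\|$.

Otherwise, choose a largest Jordan block among those whose eigenvalue has maximal modulus. Let it have eigenvalue $\lambda_+$, size $d_++1$ and cyclic vector $v_+$. Define $\lambda_-,d_-,v_-$ in the same way for the minimal modulus. Then $|\lambda_+|>1>|\lambda_-|$. Choose $f$ with
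$$f(v_\pm)=\pm1,\qquad f((\gamma-\lambda_\pm)^{d_\pm}v_\pm)\ne0,$$
and put $v=v_++v_-$. Then $f(v)=0$, and as $j\to\pm\infty$,

$$|f(\gamma^jv)|\asymp|j|^{d_\pm}|\lambda_\pm|^j\asymp\|\gamma^j\|.\qquad∎$$

### 6.3. Proof of Theorem B(b)

Let $(V,b)$ be the standard real quadratic space of signature $(n,2)$, with $n\ge4$ even. Identify $\mathfrak g=\mathfrak{so}(V)$ with $\Lambda^2V$, and use the form $B$ of (3.1) in place of $\kappa$.

Here $\mathcal F$ is the set of totally isotropic planes. These are the graphs of the isometric embeddings $\mathbb R^2\to\mathbb R^n$. The group $\mathrm{SO}(n)$ acts transitively on them and has dense rational points. So $\mathcal F$ is connected and (i) holds.

We use two standard facts about real quadratic spaces.

* In a nondegenerate indefinite space of dimension at least 3, a nonempty open part of the isotropic cone is not covered by finitely many proper subspaces. In particular, an isometry preserving every isotropic line is $\pm1$.
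* In signature $(m,1)$, distinct isotropic lines are never orthogonal.

**Condition (ii).** Suppose that $\gamma\in\mathrm{SO}(V)\setminus\{\pm1\}$ and $B(x,\gamma x)=0$ on $\mathcal F$. Then for each totally isotropic plane $\ell$ we have $\gamma\ell\cap\ell^\perp\ne0$. The form on $\ell^\perp$ is semidefinite with radical $\ell$, so $\gamma\ell\cap\ell\ne0$. Thus

$$u\wedge\gamma u\wedge w\wedge\gamma w=0\quad\text{whenever } u,w \text{ are isotropic and orthogonal}.$$

Choose an isotropic $u$ with $\gamma u\notin\mathbb Ru$. We may also require $u$ to avoid the proper subspaces $\mathrm{im}(\gamma-\lambda)$ and $(\ker(\gamma-\lambda))^\perp$ for every real eigenvalue $\lambda$. Let $\pi:V\to V/\langle u,\gamma u\rangle$ be the projection.

The quadratic map $w\mapsto\pi w\wedge\pi\gamma w$ on $u^\perp$ vanishes on the zero set of the indefinite form $b|_{u^\perp}$. It therefore equals $b(w,w)\theta$ for a fixed bivector $\theta$. If $\theta\ne0$, then $\pi w$ lies in the plane determined by $\theta$ for every nonisotropic $w\in u^\perp$. This is impossible, because $\dim\pi(u^\perp)\ge n-1\ge3$.

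So $\pi\gamma w$ and $\pi w$ are dependent for all $w\in u^\perp$. As $\pi|_{u^\perp}$ has rank at least 2, it follows that $\pi\gamma=\lambda\pi$ on $u^\perp$ for a single $\lambda\in\mathbb R$.

Put $T=\gamma-\lambda$. Then $T(u^\perp)\subseteq\langle u,Tu\rangle$, so $\lambda$ is an eigenvalue. By the choice of $u$, we have $u\notin\mathrm{im}\,T$ and $V=u^\perp+\ker T$. Hence $T(V)\subseteq\mathbb R\,Tu$.

So $\ker T$ contains a hyperplane, and hence a nonisotropic vector. This gives $\lambda=\pm1$. Then $\lambda\gamma$ is a nontrivial isometry fixing a hyperplane pointwise, so it is a reflection. But $\det(\lambda\gamma)=1$ because $\dim V$ is even. This contradiction proves (ii).

**Condition (iii).** Let $\gamma\in\mathrm{SO}(n,2;\mathbb Z)$ have infinite order. With the standard Euclidean norm, both $B(x,\gamma^jx)$ and $\|\Lambda^2\gamma^j\|$ are even functions of $j$. So we need only consider $j\to+\infty$.

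We will use the following observation twice.

$(*)$ *If $M$ is a rank one operator on $\Lambda^2V$, then $B(x,Mx)$ is not identically zero on $\mathcal F$.*

Indeed, it is a product of two nonzero linear forms, each with nowhere dense zero set in $\mathcal F$.

Let $E\subseteq V$ be the invariant subspace belonging to the eigenvalues of modulus greater than 1. It is totally isotropic, so $\dim E\le2$.

*Case 1: $\dim E=2$.* The number $\mu=\det(\gamma|_E)$ is a simple, strictly dominant eigenvalue of $\Lambda^2\gamma$. So $\mu^{-j}\Lambda^2\gamma^j$ converges to a rank one operator, and $(*)$ applies.

*Case 2: $E=0$.* By Kronecker's theorem, $\gamma=\sigma\exp\nu$, where $\sigma\in\mathrm{SO}(V)$ has finite order and commutes with a nilpotent element $\nu\ne0$. Let $d$ be the degree of the polynomial $t\mapsto\Lambda^2\exp(t\nu)$, and let $M$ be its leading coefficient. Then
$$\Lambda^2\gamma^j=j^d\sigma^jM+O(j^{d-1}).$$
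It suffices to show, for each of the finitely many $\tau\in\langle\sigma\rangle$, that $B(x,\tau Mx)$ is not identically zero on $\mathcal F$. We can then choose $x$ outside all their zero sets.

Embed $\nu$ in an $\mathfrak{sl}_2$-triple. The sum $V_+$ of its positive weight spaces in $V$ is totally isotropic, so it has dimension 1 or 2. If $\dim V_+=2$, the top weight space of $\Lambda^2V$ is the line $\Lambda^2V_+$. Then $M$ has rank one, and $(*)$ applies.

Suppose $\dim V_+=1$. Jordan blocks of even size occur in pairs, so $\nu$ has one block of size 3 and all its other blocks have size 1. Therefore

$$\nu v=b(p,v)e-b(e,v)p,\qquad \nu^2v=-b(e,e)\,b(p,v)\,p, \tag{6.1}$$

with $p\neq 0$ isotropic and $e\in p^\perp$ nonisotropic. Since $\tau$ commutes with $\nu$, we have $\tau p=\pm p$.

Given any isotropic $w\in p^\perp\setminus\mathbb Rp$, choose an isotropic $u\perp w$ with $b(u,p)=1$, and put $x=u\wedge w$. Such planes are dense in $\mathcal F$. Let $r_e$ be the reflection in $e$. Expanding $\exp(t\nu)u\wedge\exp(t\nu)w$ gives $d=2$ and

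$$Mx=-\tfrac12b(e,e)\,p\wedge r_ew,\qquad B(x,\tau Mx)=\mp\tfrac12b(e,e)\,b(w,\tau r_ew).$$

Suppose this always vanishes. Then $\tau r_e$ preserves every isotropic line of the space $L=p^\perp/\mathbb Rp$, which has signature $(n-1,1)$. So it acts on $L$ as $\pm1$, and it has determinant 1 there because $n$ is even. But $\det(\tau|_L)=\det\tau=1$ and $\det(r_e|_L)=-1$. This is a contradiction.

*Case 3: $\dim E=1$.* There are isotropic eigenvectors $p,p'$ with eigenvalues $\lambda,\lambda^{-1}$, where $|\lambda|>1$ and $b(p,p')=1$. The space $L=\langle p,p'\rangle^\perp$ has signature $(n-1,1)$. All eigenvalues of $R=\gamma|_L$ have modulus 1.

Let $\xi,\xi'\in L$ span distinct isotropic lines, and put $\beta=b(\xi,\xi')\ne0$. The bivector

$$x=(p+\xi')\wedge(\xi-\beta p')$$

is extremal. For some constant $c$ we have

$$B(x,\gamma^jx)=\beta\lambda^jb(\xi',R^j\xi)+O(j^c),\qquad\|\Lambda^2\gamma^j\|=O(|\lambda|^j\|R^j\|).$$

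It remains to choose $\xi,\xi'$ with $\liminf_{j\to\infty}|b(\xi',R^j\xi)|/\|R^j\|>0$.

If $R$ is not semisimple, the logarithm of its unipotent part has the form (6.1), because $L$ has Witt index 1. Hence $R^j=\pm c'j^2\,b(\eta,\cdot)\eta+O(j)$ for some isotropic $\eta\neq 0$ and some $c'\ne0$. Choose $\xi,\xi',\eta$ on three distinct isotropic lines.

If $R$ is semisimple, the closure $A$ of $\langle R\rangle$ is a compact abelian Lie group. Its orbits on the sphere $S^{n-2}$ of isotropic lines in $L$ are finite disjoint unions of tori. Since $n-2\ge2$, no orbit is the whole sphere. Choose the lines of $\xi$ and $\xi'$ in different orbits. Then $b(\xi',a\xi)\ne0$ for all $a\in A$, and compactness gives a positive lower bound.

This proves (iii), and with it Theorem B. ∎

## 7. Proof of Corollary C

**(1)** By Theorem A, $\mathrm{Sp}_4(\mathbb Z)$ and the infinite simple linear group $\mathrm{Sp}_4(\mathbb Q)/\{\pm1\}$ are IG. Neither is virtually solvable.

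For a torsion-free example, write $Q=\mathrm{Sp}_4(\mathbb Z/3)$ as $F/N$ with $F$ free of finite rank. The group $\Delta=F/[N,N]$ is well known to be torsion-free. It is finitely generated and virtually abelian, so it is linear over $\mathbb Z$.

Let $\Gamma$ be the fibre product of $\mathrm{Sp}_4(\mathbb Z)$ and $\Delta$ over $Q$. It has finite index in their direct product, so it is finitely presented and linear over $\mathbb Z$. It is torsion-free, because $\Delta$ and the level 3 congruence subgroup are torsion-free. Finally, $\Gamma$ maps onto $\mathrm{Sp}_4(\mathbb Z)$ with abelian kernel. So it is not virtually solvable, and it is IG because the class of IG groups is closed under extensions [W].

**(2)** Both $\mathrm{Sp}_4(\mathbb Z)$ and $\mathrm{SL}_3(\mathbb Z[i])$ have finite congruence kernel [BMS]. The first is IG by Theorem A, and the second is not IG by Theorem B.

**(3)** Theorem A(c) applies to $\mathrm O(n,2;\mathbb Z)$. For odd $n$ this group equals $\mathrm{SO}(n,2;\mathbb Z)\times\{\pm1\}$, so its quotient $\mathrm{SO}(n,2;\mathbb Z)$ is IG. For even $n$, apply Theorem B(b).

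**(4)** The group $\mathrm{Sp}_4(\mathbb Z)$ is IG by Theorem A, and it is not FIG by [KLS, Theorem 1.1]. ∎
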